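\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks]{hyperref}

\newcommand\CC{\mathbb C}
\newcommand\Gm{\mathbb G_m}
\renewcommand\P{\mathbb P}
\newcommand\TT{\mathbb T}
\newcommand\E{\mathcal E}
\newcommand\K{\mathcal K}
\newcommand\M{\mathcal M}
\newcommand\Mbar{\overline{\mathcal M}}
\newcommand\N{\mathcal N}
\renewcommand\O{\mathcal O}
\newcommand\cP{\mathcal P}
\newcommand\U{\mathcal U}
\newcommand\sHom{\mathcal Hom}
\newcommand\sEnd{\mathcal End}
\DeclareMathOperator\id{id}
\DeclareMathOperator\Ext{Ext}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\Tor{Tor}
\DeclareMathOperator\Sym{Sym}
\DeclareMathOperator\cone{cone}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\at{at}
\DeclareMathOperator\ch{ch}
\DeclareMathOperator\rank{rank}
\DeclareMathOperator\Stab{Stab}

\newtheorem{mainthm}{Theorem}
\renewcommand\themainthm{\Alph{mainthm}}
\newtheorem{prop}{Proposition}[section]
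\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\numberwithin{equation}{section}

\title[Universal objects on K3 surfaces]{Universal objects on K3 surfaces, $\P$-functors, and differential forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\M$ be the stack of semistable objects on a K3 surface $S$ with any Mukai vector of positive square, primitive or not. We show that the universal object gives a $\P$-functor from $D^b(S)$ to the quasi-BPS category of $\M$ as soon as one object of $\M$ is stable, and that this condition is necessary. For smooth moduli spaces we extend the formula for the monad to differential forms of every degree but the middle one, where it fails. It follows that manifolds of $K3^{[n]}$ type, $n \ge 2$, have rigid tangent bundle. We also show that the universal functors of birational moduli spaces are intertwined by a derived equivalence, as Addington, Donovan, and Meachan conjectured.
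\end{abstract}

\maketitle

\section*{Introduction}

If $M$ is a $2n$-dimensional moduli space of sheaves on a K3 surface $S$, then the universal sheaf turns objects on $S$ into (twisted) objects on $M$. Addington \cite{add} conjectured that for smooth compact $M$ this is a $\P^{n-1}$-functor. Roughly, this means that it tensors all Ext groups with $H^*(\P^{n-1},\CC)$, and it yields an autoequivalence of the target. He proved the conjecture for Hilbert schemes. Addington, Donovan, and Meachan \cite[Thm.~A]{adm} proved it for Mukai vectors $(0,1,d+1-g)$ on K3 surfaces of Picard rank 1, using the autoduality of compactified Jacobians of integral curves. Markman and Mehrotra \cite{mm} treated Hilbert schemes independently, showed that the functor is always faithful, and obtained further cases from a rigidity property of hyperholomorphic sheaves; see also \cite{mmv}.

We prove a statement that contains the conjecture and needs neither smoothness, nor a primitive Mukai vector, nor a generic stability condition.

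\begin{mainthm}\label{A}
Let $S$ be a complex projective K3 surface, possibly twisted, let $\sigma$ be any stability condition in Bridgeland's component $\Stab^\dagger(S)$, and let $v$ be any Mukai vector with $v^2 = 2n-2 > 0$. Let $\M$ be the stack of $\sigma$-semistable objects of class $v$, let $F\colon D^b(S) \to D^b(\M)$ be the functor given by the universal object, and let $R$ be its right adjoint. Then
\[ RF \cong \id \oplus [-2] \oplus \dotsb \oplus [-2n+2] \]
if and only if $\M$ contains a stable object. In that case $F$ is a $\P^{n-1}$-functor to the quasi-BPS category $\TT \subset D^b(\M)$, and its $\P$-twist $P_F$ is an autoequivalence of $\TT$.
\end{mainthm}

Stable objects exist whenever $\sigma$ is generic. Gieseker semistability is a special case, by \cite[\S14]{br_k3} and \cite[\S6]{toda}. If all semistable objects are stable then $\TT = D^b(M,\alpha)$, where $\alpha$ is the obstruction to a universal object, and we obtain Addington's conjecture. For non-primitive $v$ and generic $\sigma$, the category $\TT$ is the weight-one reduced quasi-BPS category of P\u adurariu and Toda \cite{pt}, which plays the role of a crepant resolution of the singular moduli space; we recall it in \S\ref{weights}. For example, we get a $\P^4$-functor over O'Grady's singular tenfold, and we can allow torsion sheaves on reducible and non-reduced curves (compare \cite[Rmk.~2.2]{adm}).

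On a smooth moduli space, the formula for $RF$ is the case $i=0$ of the following.

\begin{mainthm}\label{B}
Suppose that every object of $\M$ is stable, so the moduli space $M$ is a smooth projective $2n$-fold, and let $0 \le i \le 2n$. Then
\[ R(\Omega^i_M \otimes F(-)) \cong \id \otimes W^i \]
for a graded vector space $W^i$ if and only if $i \ne n$. The space $W^i$ lives in degrees $\equiv i \pmod 2$, and up to isomorphism it depends only on $n$ and $i$.

Consequently, on any hyperk\"ahler manifold $X$ of $K3^{[n]}$ type, $n \ge 2$, we have $H^q(X,\Omega^i_X \otimes T_X) = 0$ for $i \ne n$ and $q \equiv i \pmod 2$. In particular $\Ext^1(T_X,T_X) = 0$.
\end{mainthm}

\noindent For $n=2$ the last assertion is due to Gavran \cite{gavran}.

\subsection*{Outline of the argument}
In \S\ref{diagonal} we work on a smooth, possibly non-compact moduli space $N$ of stable objects, with universal functor $G$. We show that for $2i < \dim N$, every compactly supported map $Ga \to Gb \otimes \Omega^i_N[q]$ is built from maps $a \to b[*]$, Atiyah classes, and tautological classes. This is a matrix-valued form of Markman's diagonal argument \cite{markman}. It rests on the Cayley--Hamilton identity in Procesi's multilinear form \cite{procesi}, and on the vanishing of a symmetric power of the Ext complex off the diagonal, which Krug has used for another purpose \cite{krug}. Theorem \ref{B} follows.

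That argument does not apply to $\M$ itself, because there are maps between different semistable objects. In \S\ref{hecke} we take $\sigma$ generic, reduce to the case where $\M$ consists of vector bundles, and modify these at a point. An open subset of the resulting projective bundle over $S \times \M$ is a compact subvariety of a smooth moduli space $N$. Pushing forward to $N$ turns cohomology classes on $\M$ into forms of high degree, to which \S\ref{diagonal} applies, and Teleman's quantization theorem shows that no information is lost. Hecke correspondences go back to the analogous problem on curves \cite{nr}, and were recently used to study tautological classes in BPS cohomology \cite{dhksv}. In \S\ref{walls} we treat non-generic $\sigma$ and finish the proof of Theorem \ref{A}.

\subsection*{Intertwinement of birational models}
In \S\ref{flops} we combine our weight estimates with Halpern-Leistner's window theorem \cite{hl_k3} to prove the conjecture stated in the introduction of \cite{adm}.

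\begin{mainthm}\label{C}
Let $S$ be untwisted, $v$ primitive, and $\sigma$ generic, and let $M'$ be a smooth projective $K$-trivial birational model of $M$. Then $M'$ is the moduli space of $\sigma'$-stable objects of class $v$ for some $\sigma'$ such that there is an equivalence $\Phi\colon D^b(M,\alpha) \to D^b(M',\alpha')$ with $F' \cong \Phi \circ F$. Hence $P_{F'} \cong \Phi P_F \Phi^{-1}$.
\end{mainthm}

\noindent This was checked in \cite[\S3]{adm} for a flop of the Hilbert scheme of $g \le 5$ points on a K3 surface of genus $g$. As there, the choice of $\sigma'$ is part of the statement.

\subsection*{Conventions}
Functors are derived, and isomorphisms of Fourier--Mukai functors are isomorphisms of kernels. Stacks are classical, and objects of $\M$ have a fixed phase. We represent Brauer classes by cocycles of roots of unity and suppress them from the notation. Twisted complexes then have Atiyah classes and Chern characters $\ch = \tr\exp(\at)$ in Hodge cohomology, and roots of line bundles exist as twisted line bundles. We ignore signs that play no role.

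\section{Review of \texorpdfstring{$\P$}{P}-functors and moduli stacks}

\subsection{\texorpdfstring{$\P$}{P}-functors}
Following \cite[\S3]{add}, a functor $F$ with adjoints $L \dashv F \dashv R$ is a \emph{$\P^{n-1}$-functor} with cotwist $[-2]$ if three conditions hold: $RF \cong \bigoplus_{i=0}^{n-1} [-2i]$; multiplication by the summand $[-2]$ in the monad $RF$ induces a unitriangular map from the first $n-1$ summands to the last $n-1$; and $L \cong R[2n-2]$.

Fix a symplectic form $\omega$ on $S$. Given a perfect complex $\U$ on $S \times Y$, let $\at_S$ be its Atiyah class in the direction of $S$. Define $h \in H^2(Y,\O_Y)$ by letting $\omega \otimes h$ be the component of $\frac12\tr(\at_S^2)$ in $H^0(\Omega^2_S) \otimes H^2(\O_Y)$. It is additive in $\U$ and compatible with pullback. The functor $F$ with kernel $\U$ sends $f \in \Ext^j(\O_y,\O_y) = \bigwedge^j T_yS$ to the contraction of $f$ with $\at_S^j/j!$. Since $H^0(\Omega^1_S)=0$, we get
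\begin{equation}\label{trace}
\tr F(f) = 0 \quad (j=1), \qquad\qquad \tr F(f) = \pm\omega(f)\,h \quad (j=2).
\end{equation}
Now take $Y = \M$ and $\U$ universal. The maps $h^i\colon F[-2i] \to F$ give a map
\[ \kappa\colon \textstyle\bigoplus_{i=0}^{n-1}\, [-2i] \to RF. \]

Let $\mathcal T \subset D^b(\M)$ be a thick subcategory containing the image of $F$. We define the twist as in \cite{segal}, using dg enhancements. A cocycle for $h$ makes $\mathcal T$ linear over the free commutative dg algebra $\CC[h]$. So $F \dashv R$ extends to a $\CC[h]$-linear adjunction $\hat F \dashv \hat R$ between $D^b(S) \otimes \CC[h]$ and $\mathcal T$, with $\hat F\hat R = \cone(FR[-2] \to FR)$. We put $P_F = \cone(\hat F \hat R \to \id)$. The next lemma is essentially Addington's; we include a proof because our target is not a variety.

\begin{lem}\label{twist}
If $\kappa$ is an isomorphism and $R[2n-2]$ is left adjoint to $F\colon D^b(S) \to \mathcal T$, then $F$ is a $\P^{n-1}$-functor and $P_F$ is an autoequivalence of $\mathcal T$.
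\end{lem}
\begin{proof}
The summand $[-2]$ acts on $RF$ as multiplication by $h$, which gives the first claim.

Since $\kappa$ is an isomorphism, the unit $\O_\Delta \otimes \CC[h] \to RF$ kills an element $h^n - \sum_{i<n} c_i h^i$ with $c_i \in H\!H^{2n-2i}(S)$. The cone on multiplication by this element is $\bigoplus_{i<n} \O_\Delta h^i$, so it maps isomorphically to $RF$. Thus the cone on the unit is $\O_\Delta \otimes \CC[h][1-2n]$, and the triangle identity gives $P_F F \cong F[2-2n]$. Now $\Ext^*(Fa,Fb)$ is spanned by the maps $h^iF(f)$, and $P_F$ is $\CC[h]$-linear, so $P_F$ is fully faithful on the image of $F$.

On $\ker R$ it is the identity. As $\ker R = \ker L$, the image of $F$ and $\ker R$ are orthogonal in both directions and together form a spanning class. The functor $P_F$ has both adjoints because $F$ and $R$ do, so it is fully faithful by \cite[Thm.~2.3]{br_equiv}. Its image is then triangulated, and contains $P_FK$ and $FRK$ for every $K$, hence contains $K$.
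\end{proof}

\subsection{Moduli stacks}\label{stacks}
Let $Z$ be the central charge of $\sigma$, and let $\cP$ be the finite-length abelian category of semistable objects of our fixed phase. Call a class $x$ \emph{effective} if $x^2 \ge -2$ and $Z(x)/Z(v)$ is real and positive. The real classes with $Z(x)/Z(v) \in \mathbb R$ form a space of signature $(1,\rho(S))$. A non-zero integral class in this space with $x^2 \ge 0$ is effective exactly when it lies in the closure of the positive cone containing $v$. Also, $Z$ does not vanish on any class of square $-2$. We use the following facts.

\begin{enumerate}
\item The stack $\M$ is of finite type and has a proper good moduli space $M$. Maps $\mathbb A^1/\Gm \to \M$ correspond to filtrations in $\cP$. See \cite[\S7]{ahh} and \cite[\S21]{families}.

\item Walls for a class $x$ are locally finite, and $\sigma$ is \emph{generic} for $x$ if it lies on none. In that case, stable factors of semistable objects of class $x$ have class in $\mathbb Qx$. If $x \neq 0$ and $x^2 \ge -2$, the moduli space is non-empty and projective. For primitive $x$ with $x^2>0$ it is of $K3^{[n]}$ type. For primitive $x$ with $x^2=0$ it is a K3 surface, and the universal object gives a twisted derived equivalence. See \cite{myy}, \cite{bm_proj}, and \cite[\S\S2--3]{bm_mmp}. Since semistability is a closed condition, for any $\sigma$ every effective class is the class of an object of $\cP$.

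\item Let $E = \bigoplus B_j \otimes V_j$ be a polystable object of $\M$, let $\mathsf G = \prod \mathrm{GL}(V_j)$, and let $X = \Ext^1(E,E)$, a space of representations of a doubled quiver, with moment map $\mu$. After completing the good moduli spaces at $E$ and at $0$, the stack $\M$ becomes $\mu^{-1}(0)/\mathsf G$. See \cite[\S5]{davison}, and also \cite{as,hl_k3}. We call this the \emph{local model}. By (1), subobjects in $\cP$ correspond to subrepresentations.
\end{enumerate}

The next lemma is a variant of Bayer and Macr\`i's description of totally semistable walls \cite[Thm.~5.7]{bm_mmp}.

\begin{lem}\label{numerical}
The following are equivalent.
\begin{enumerate}
\item[(a)] $\M$ contains a stable object.
\item[(b)] There is no effective $a$ with $a^2=-2$ and $\langle a,v\rangle<0$, and no effective $u$ with $u^2=0$ and $\langle u,v\rangle = 1$.
\item[(c)] $\langle v_1,v_2\rangle \ge 2$ whenever $v = v_1+v_2$ and $v_1,v_2$ are classes of non-zero objects of $\cP$.
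\end{enumerate}
They hold for generic $\sigma$. When they hold, $\M$ is a reduced local complete intersection in which stable objects are dense, and $\dim M = 2n$.
\end{lem}
\begin{proof}
(a)$\Rightarrow$(b). Let $E \in \M$ be stable. For any other stable $B \in \cP$, the groups $\Ext^*(B,E)$ lie in degree 1, so $\langle v(B),v\rangle \ge 0$. As $v^2>0$, every object of $\cP$ pairs non-negatively with $v$, which excludes $a$. Given $u$, take the K3 surface of objects of class $u$ that are stable for a nearby generic stability condition. None of them has $E$ as a $\sigma$-stable factor, because $v^2>1$. So the Fourier--Mukai transform of $E$ is a shifted line bundle, and $v^2=-2$, a contradiction.

(b)$\Rightarrow$(c). By (b) and the signature, effective classes pair non-negatively with $v$, hence so do $v_1$ and $v_2$. Suppose $c = \langle v_1,v_2\rangle \le 1$. Then $v_j^2 = \langle v_j,v\rangle - c \ge -1$, so $v_j^2 \ge 0$ and $c \ge (v_1^2v_2^2)^{1/2}$. If $c=0$ then $v_1,v_2$ are proportional and isotropic, so $v^2=0$. If $c=1$ then some $v_j$ is isotropic with $\langle v_j,v\rangle=1$. Both are excluded.

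(c)$\Rightarrow$(a). In every local model, (c) says that the dimension vector lies in Crawley-Boevey's set $\Sigma_0$ \cite[Cor.~5.7]{cb}. By \cite[Thm.~1.2]{cb}, $\mu^{-1}(0)$ is then an integral complete intersection of codimension $\dim \mathsf G-1$, and its general point is a simple representation. This also proves the last sentence of the lemma.

For generic $\sigma$, the $v_j$ are positive multiples of one integral class of square at least 2, so (c) holds.
\end{proof}

\subsection{Weights and the quasi-BPS category}\label{weights}
Assume that $\M$ contains a stable object. Fix a real linear form $\zeta$ on the Mukai lattice with $\zeta(v)=1$ that is positive on all stable factors of objects of $\M$, for example $\operatorname{Re}(Z/Z(v))$. For generic $\sigma$ the choice does not matter.

A \emph{grading} $\nu$ of $E \in \M$ is a decomposition $E = \bigoplus E_k$, on which $\Gm$ acts with weights $k$. Let $|\nu|$ be the difference between the largest and smallest $k$ that occur, and put
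\begin{equation}\label{c_nu}
\delta_\nu = \sum_k k\,\zeta(v(E_k)), \qquad c_\nu = \sum_{t \in \mathbb Z} \langle v(E_{\le t}), v(E_{>t})\rangle \ \ge\ 2|\nu|.
\end{equation}
The inequality is Lemma \ref{numerical}(c). Let $\iota$ be the equivariant embedding of the miniversal deformation space of $E$ in the completion of $\Ext^1(E,E)$. For $K \in D^b(\M)$, let $m_\nu(K)$ be the largest weight of the derived fiber of $\iota_*K$ at the origin, and let $w_\nu(K) = m_\nu(K) - m_\nu(\O_\M)$.

\begin{defn}
The \emph{quasi-BPS category} $\TT$ consists of the $K \in D^b(\M)$ with
\begin{equation}\label{window}
w_\nu(K) \le \tfrac12 c_\nu + \delta_\nu \qquad \text{for all }\nu.
\end{equation}
We call $K$ \emph{small} if scalar automorphisms act trivially on it and $w_\nu(K)<c_\nu$ whenever $|\nu|>0$.
\end{defn}

For polystable $E$, let $x_\nu$ and $\gamma_\nu$ be the sums of the positive weights of $\nu$ on $X$ and on $\operatorname{Lie}\mathsf G$. Then $c_\nu = x_\nu - 2\gamma_\nu$, and the Koszul complex gives $m_\nu(\O_\M) = \gamma_\nu$. So \eqref{window} becomes $m_\nu(K) \le \frac12 x_\nu + \delta_\nu$, the window condition of \cite{hl_k3,pt}.

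\begin{lem}\label{small}
We have $Fa \in \TT$ for all $a$. If $K \in \TT$ then $K \otimes (Fa)^\vee$ is small. The sheaf $\O_\M$ is small, and duals of small objects are small.
\end{lem}
\begin{proof}
Let $k_- \le k_+$ be the extreme weights of $\nu$. Then $k_- \le \delta_\nu \le k_+$, with strict inequalities if $|\nu|>0$. On the deformation space, $Fa$ is a finite free complex with generators of weights in $[k_-,k_+]$. Hence $w_\nu(Fa) \le k_+ \le \delta_\nu + |\nu|$, and for $|\nu|>0$,
\[ w_\nu(K \otimes (Fa)^\vee) \le \tfrac12 c_\nu + \delta_\nu - k_- < \tfrac12 c_\nu + |\nu|. \]
Now use \eqref{c_nu}, which also shows that $\O_\M$ is small. Grothendieck duality for the regular embedding $\iota$ gives $w_\nu(K^\vee) = w_{-\nu}(K)$, and $c_{-\nu} = c_\nu$.
\end{proof}

We will use the quantization theorem in the following form; see \cite[\S2]{teleman} and \cite[\S3]{hl_git}. Let a reductive group act on a smooth variety, and let $\Sigma$ be a closed union of Kempf--Ness strata. For a stratum with cocharacter $\nu$, let $\eta_\nu$ be the $\nu$-weight of the determinant of its conormal bundle along its $\nu$-fixed locus. If an equivariant vector bundle has $\nu$-weights $<\eta_\nu$ there for every stratum, then its local cohomology along $\Sigma$ has no invariants.

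In the local model, $\iota_*K$ has a finite minimal resolution by bundles $\O_X \otimes U$. If $K$ is small then
\begin{equation}\label{resolution}
\text{all $\nu$-weights of these $U$ are } < x_\nu - \gamma_\nu, \text{ for every non-central } \nu.
\end{equation}
Completion is flat, so we may apply the theorem term by term.

\begin{lem}\label{wallcross}
Let $\M_+ \subset \M$ be the open substack of objects that are semistable for a nearby generic stability condition. If $K$ is small then $H^*(\M,K) = H^*(\M_+,K)$.
\end{lem}
\begin{proof}
We compare the pushforwards to $M$ in each local model. We may assume the nearby central charge is rational. An object lies outside $\M_+$ exactly when it has a filtration in $\cP$ on which the associated determinant line bundle has negative weight. In the local model this line bundle is a character of $\mathsf G/\Gm$. So by the Hilbert--Mumford criterion, the complement of $\M_+$ is cut out by the unstable locus in $X$ for that character. Its strata have non-central $\nu$ and $\eta_\nu = x_\nu-\gamma_\nu$. Apply \eqref{resolution}.
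\end{proof}

\section{The diagonal}\label{diagonal}

Let $N$ be a smooth quasi-projective moduli space of stable objects on $S$, of dimension $2m \ge 4$. Let $\E$ be a twisted universal object and $G$ the functor with kernel $\E$. Let $\mathsf R \subset \bigoplus H^q(N,\Omega^p_N)$ be the subring generated by the K\"unneth components of $\ch(\E)$.

\begin{prop}\label{key}
Let $Y \subset N$ be a closed subset that is projective, let $i<m$, and let $a,b \in D^b(S)$. Put $T = \sHom(Ga,Gb)$. Every class in the image of
\[ H^*_Y(N, T \otimes \Omega^i_N) \to H^*(N, T \otimes \Omega^i_N) \]
is a sum of classes $\alpha \cdot \at(Gb)^l \circ G(f)$ with $\alpha \in \mathsf R$, $l \ge 0$, and $f \in \Ext^*(a,b)$.
\end{prop}

We use subscripts $1,2$ for pullbacks from the factors of $N \times N$. For objects $A,B$ on $S \times N \times N$, write $[A,B]$ for the pushforward of $\sHom(A,B)$ to $N \times N$. Let $\K = [\E_2,\E_1]$. Serre duality on $S$ gives
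\begin{equation}\label{endK}
\sEnd(\K) = [\E_2,\E_1] \otimes [\E_1,\E_2][2].
\end{equation}
By stability, $\K[1]$ is a vector bundle of rank $2m-2$ off the diagonal $\Delta$. So with $k=2m-1$, the complex $\Sym^k \K$ is supported on $\Delta$.

Let $\varepsilon$ be the projector of $\K^{\otimes k}$ onto $\Sym^k\K$. Taking the trace over the last $k-1$ factors, define
\[ \theta = \tr_{2,\dots,k}\big(\varepsilon \circ (1 \otimes \at(\K)^{\otimes (k-1)})\big) \in H^{2m-2}\big(N \times N, \sEnd(\K) \otimes \Omega^{2m-2}\big). \]
Expanding $\varepsilon$ gives
\begin{equation}\label{cycles}
\theta = \frac1{k!} \sum_{g \in \mathfrak S_k} \at(\K)^{\ell_0-1} \prod_{j \ge 1} \tr\big(\at(\K)^{\ell_j}\big),
\end{equation}
where $\ell_0$ is the length of the cycle of $g$ containing $1$, and $\ell_1,\ell_2,\dotsc$ are the lengths of the other cycles.

By \eqref{endK}, the lowest cohomology sheaf of $\Delta^*\sEnd(\K)$ lies in degree $-2$ and is freely generated by $\id \otimes \id$. Let $\N_\Delta \cong T_N$ be the normal bundle of $\Delta$. A section $\tau$ of
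\[ \textstyle\bigwedge^2 T_N = \bigwedge^{2m-2}\N_\Delta^\vee \otimes \det \N_\Delta \ \subset\ \Omega^{2m-2}_{N\times N}|_\Delta \otimes \det \N_\Delta \]
therefore gives a class of degree $2m-2$ in $\Delta^!(\sEnd(\K) \otimes \Omega^{2m-2})$. Write $\Delta_*(\id \otimes \id \otimes \tau)$ for its image under $\Delta_*\Delta^! \to \id$.

\begin{lem}\label{theta}
We have $\theta = \Delta_*(\id \otimes \id \otimes \tau)$ for an everywhere non-degenerate bivector field $\tau$ on $N$.
\end{lem}
\begin{proof}
First we recall the local form of $\K$; compare \cite{markman} and \cite[\S3.1]{gz}. \'Etale locally near a point of $\Delta$, it is a minimal complex
\[ \O \xrightarrow{x} \O^{2m} \xrightarrow{x'} \O. \]
Both maps vanish on $\Delta$. Their normal derivatives are the Kodaira--Spencer isomorphism and its Serre dual, so the entries of each map form a regular sequence generating the ideal of $\Delta$. Since $x'x=0$, exactness of the Koszul complex gives $x' = x^t J$ with $J$ alternating, and $J$ is invertible. After a change of basis $J$ is constant. Thus $\K$ is the pullback, along the smooth map $x$ to the symplectic vector space $V = (\CC^{2m},J)$, of the tautological complex $\K_0 = [\O_V \to V \otimes \O_V \to \O_V]$.

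The class whose partial trace is $\theta$ lies in the cohomology of $\sHom(\K^{\otimes k},\Sym^k\K) \otimes \Omega^{2m-2}$, which is supported on $\Delta$. So $\theta$ has a canonical lift $\hat\theta$ to cohomology with supports in $\Delta$, and this lift commutes with smooth pullback.

Locally $\sEnd(\K)$ begins in degree $-2$ with $(x,\pm x')\colon \O \to \O^{4m}$. So its local cohomology sheaves along $\Delta$ vanish below degree $2m-2$. In degree $2m-2$ we get the annihilator of the ideal of $\Delta$ in $\mathcal H^{2m}_\Delta(\O)$, which is $\det\N_\Delta$. The same is true of the cohomology sheaves of $\Delta^!\sEnd(\K)$. Hence $\hat\theta = \Delta_*(\id \otimes \id \otimes \tau)$ for a unique section $\tau$ of $\Omega^{2m-2}_{N \times N}|_\Delta \otimes \det\N_\Delta$. Locally, and up to a unit, $\tau$ is the pullback of the corresponding element
\[ \textstyle \tau_0 \in \bigwedge^{2m-2}V^\vee \otimes \det V = \bigwedge^2V \]
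for $\K_0$. This element is $\mathrm{Sp}(V)$-invariant, so it is non-degenerate unless it is zero.

To see that $\tau_0 \ne 0$, extend $\K_0$ to the complex $\O(-1) \to V \otimes \O \to \O(1)$ on $\P(V \oplus \CC)$. This is a shifted vector bundle away from the origin of $V$, so its class $\theta$ would vanish if $\tau_0$ did. Let $H$ be the hyperplane class. Then $\tr(\at^\ell) = (1+(-1)^\ell)H^\ell$ for $\ell \ge 1$. By \eqref{cycles}, every permutation contributes a non-negative multiple of $H^{2m}$ to $\tr(\theta \circ \at^2)$, and the $k$-cycles contribute positively. So $\theta \ne 0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
The two factors of \eqref{endK} act by maps $G_2b \to G_1b$ and $G_1a \to G_2a$, so composition gives a map
\[ \gamma\colon \sEnd(\K) \otimes T_2 \to T_1[2]. \]
For $\psi \in H^q_Y(N,T \otimes \Omega^{i+2})$, put
\[ \Theta(\psi) = \textstyle\int_2 \gamma(\theta \cdot \psi_2) \ \in H^q(N,T \otimes \Omega^i). \]
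Here $\int_2$ takes the part of top form degree in the second factor and applies the trace $H^{2m}_Y(N,\omega_N) \to \CC$. We compute $\Theta(\psi)$ in two ways.

First use Lemma \ref{theta} and the projection formula. On the diagonal, $\gamma(\id \otimes \id \otimes \psi) = \psi$. In local coordinates $z,z'$ on the two factors, $\tau$ is the contraction of a bivector with $\bigwedge_j (dz_j - dz'_j)$. Wedging this with a form in the $dz'_j$ and taking the coefficient of $\bigwedge_j dz'_j$ contracts that form with the bivector and replaces $dz'$ by $dz$. So $\Theta(\psi) = \pm\, \tau \lrcorner\, \psi$, with supports forgotten. For $i<m$, the Lefschetz decomposition shows that $\tau \lrcorner \colon \Omega^{i+2} \to \Omega^i$ is a split surjection of vector bundles. Hence every class in the statement has the form $\Theta(\psi)$.

For the second computation, let $t\colon T \to \operatorname{RHom}(a,b) \otimes \O_N[2]$ be the Serre dual of $G\colon \operatorname{RHom}(b,a) \otimes \O_N \to T^\vee$. We claim that $\gamma(\id_\K \otimes -)$ is the composition
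\begin{equation}\label{frobenius}
T_2 \xrightarrow{\ t\ } \operatorname{RHom}(a,b) \otimes \O[2] \xrightarrow{\ G\ } T_1[2].
\end{equation}
Write $G_ja = [a^\vee,\E_j]$. We use dual basis notation for coevaluation maps. Thus $\id_\K$ is $\sum e_\lambda \otimes e^\lambda$ in \eqref{endK}, and $\sum g_\lambda \otimes g^\lambda$ denotes the coevaluation in $[\E_2,a^\vee] \otimes [a^\vee,\E_2][2]$. The two maps $[a^\vee,\E_1] \to [\E_2,\E_1] \otimes [a^\vee,\E_2][2]$ given by
\[ \textstyle p \mapsto \sum e_\lambda \otimes e^\lambda p \qquad\text{and}\qquad p \mapsto \sum p\,g_\lambda \otimes g^\lambda \]
agree in the derived category. Indeed, by cyclicity of the Serre trace, both are adjoint to the map
\[ [a^\vee,\E_1] \otimes [\E_1,\E_2] \otimes [\E_2,a^\vee] \to \O[-2] \]
given by composition and trace. So $\gamma(\id_\K \otimes \phi)$ sends $p$ to $p \circ \sum g_\lambda\phi(g^\lambda)$. The last sum is $t(\phi)$, viewed in $[b^\vee,a^\vee]$, which proves the claim.

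Now $\at(\K)$ acts by $e \mapsto \at(\E)_1 \circ e - e \circ \at(\E)_2$, with the Atiyah classes taken in the direction of $N$. By Grothendieck--Riemann--Roch, $\tr(\at(\K)^\ell)$ lies in $\mathsf R \otimes \mathsf R$. So by \eqref{cycles}, $\theta$ is a sum of operators
\[ e \mapsto \alpha_1\beta_2 \cdot \at(\E)_1^l \circ e \circ \at(\E)_2^{l'}, \qquad \alpha,\beta \in \mathsf R. \]
By \eqref{frobenius}, such an operator contributes $\pm\alpha \cdot \at(Gb)^l \circ G(f)$ to $\Theta(\psi)$, where $f = \int_N t(\beta \cdot \at(Gb)^{l'} \circ \psi)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Take $N=Y=M$, and let $A^i$ denote the functor $R(\Omega^i \otimes F(-))$ or its kernel. Since $\Omega^i \cong \Omega^{2n-i}$, for $i \ne n$ we may assume $i<n$. Let
\[ V \subset \Ext^*(\U,\U \otimes \Omega^i_M) = \Ext^*_{S \times S}(\O_\Delta, A^i) \]
be the span of the classes $\alpha \cdot \at(\U)^l$ with $\alpha \in \mathsf R$. As $S$ has no odd cohomology, $V$ lives in degrees $\equiv i \pmod 2$. Proposition \ref{key} with $a = A^i(b)$ shows that $b \otimes V \to A^i(b)$ is split surjective for every $b$.

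Taking $b = \O_z$ for all $z$, we see that $A^i$ is supported on the diagonal. Fix one $z$ and choose a graded subspace $W^i \subset V$ such that $\O_z \otimes W^i \to A^i(\O_z)$ is an isomorphism. Then the cone $B$ of $\O_\Delta \otimes W^i \to A^i$ vanishes near $(z,z)$. Next let $b$ be a simple twisted vector bundle, for example one of minimal rank. By Krull--Schmidt, $A^i(b)$ is a sum of shifts of $b$. So $b \otimes W^i \to A^i(b)$ acts on cohomology sheaves by constant matrices. It is invertible near $z$, hence everywhere. Thus $B(b)=0$, and since $B$ is supported on the diagonal, $B=0$.

The pushforward of $\sEnd(\U)$ to $M$ is $\O \oplus T_M[-1] \oplus \O[-2]$; it splits because $H^3(M,\CC)=0$. Writing $p$ for the Poincar\'e polynomial of cohomology, and computing $\Ext^*(\O_\Delta,A^i)$ in two ways, we get
\[ (1+22t^2+t^4)\,p(W^i) = (1+t^2)\,p(\Omega^i_M) + t\,p(\Omega^i_M \otimes T_M). \]
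This gives the stated vanishing on $M$. The cohomology of a hyperholomorphic bundle has constant dimension along a twistor line \cite[Cor.~8.1]{verbitsky}, and any two manifolds of $K3^{[n]}$ type are joined by a chain of twistor lines \cite{huybrechts}. So the right-hand side depends only on $n$ and $i$, and the vanishing holds on every such manifold.

Finally, by Riemann--Roch,
\[ \sum_i (-1)^i \chi(a,A^i(b)) = \chi_{\mathrm{top}}(M) \cdot \rank(Fa) \cdot \rank(Fb). \]
This bilinear form has rank one, so it is not a multiple of $\chi(a,b)$. Hence $A^n$ is not a sum of shifts of the identity.
\end{proof}

\section{The Hecke correspondence}\label{hecke}

In this section $\sigma$ is generic for $v$. Our aim is the following.

\begin{prop}\label{generic}
We have $H^*(\M,\O) = \CC[h]/h^{n+1}$, and $\kappa$ is an isomorphism. For small $K$, the pairing
\begin{equation}\label{duality}
H^q(\M,K) \otimes H^{2n-q}(\M,K^\vee) \to H^{2n}(\M,\O) \to \CC
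\end{equation}
is perfect.
\end{prop}

We begin with a reduction due to Minamide, Yanagida, and Yoshioka \cite{myy}; see also \cite[\S7]{bm_proj}.

\begin{lem}\label{bundles}
After moving $\sigma$ in its chamber and replacing $S$ by a twisted Fourier--Mukai partner, we may assume that every $\O_x[-1]$ is a stable object of $\cP$. Then the objects of $\M$, and their subquotients in $\cP$, are vector bundles.
\end{lem}
\begin{proof}
The quadric $x^2=0$ has a rational point, so its rational points are dense in its real points. We can therefore perturb $\sigma$ so that the integral classes with $Z(x)/Z(v)$ real form a rank-2 lattice containing isotropic vectors. Let $u$ be an effective isotropic class with $|Z(u)|$ minimal.

Suppose that an object of class $u$ is strictly semistable. The classes of its stable factors have non-zero pairings with $u$, and these sum to zero. So one such class $a$ has $\langle u,a\rangle<0$, which forces $a^2=-2$. Then $u+\langle u,a\rangle a$ contradicts minimality. Thus the objects of $\cP$ of class $u$ are all stable, and we pass to the K3 surface that parametrizes them.

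A stable factor $B$ of an object of $\M$ has class in $\mathbb Qv$, so it is not $\O_x[-1]$. Hence $\Ext^*(B,\O_x[-1])$ lies in degree 1 for all $x$, and $B$ is a vector bundle.
\end{proof}

We work on this new surface until the last paragraph of the section. Let $r$ be the rank of the bundles, $e=r-1$, and $u = v(\O_x[-1])$, so $\langle u,v\rangle = r$. Let $\Mbar$ be the rigidification of $\M$ along the scalars. Small objects descend to $\Mbar$ with the same cohomology. Let
\[ \varpi\colon Q \to S \times \Mbar \]
be the $\P^e$-bundle of one-dimensional quotients $q\colon E_x \to \ell$. Let $s\colon Q \to S$ be the projection and $\xi = c_1(\O_Q(1))$. A point of $Q$ gives a sheaf $\tilde E = \ker(E \to \O_x)$ and an exact sequence in $\cP$,
\[ 0 \to \O_x[-1] \to \tilde E \to E \to 0. \]

Choose $\tilde\sigma$ close to $\sigma$ and generic for $v+u$, such that $u$ has smaller phase than $v$. Let $N$ be the moduli space of $\tilde\sigma$-stable objects of class $v+u$. It is smooth, symplectic, and quasi-projective, of dimension $2m$ with $m = n+r$.

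Subobjects of $\tilde E$ in $\cP$ have class $tv$ or $tv+u$ with $0 \le t \le 1$. Among the proper non-zero ones, the former have larger $\tilde\sigma$-phase than $\tilde E$ and the latter have smaller. So $\tilde E$ is $\tilde\sigma$-semistable if and only if it is $\tilde\sigma$-stable, if and only if $q$ kills no non-zero subobject of $E$ in $\cP$. Let $P \subset Q$ be the open substack where this holds.

\begin{lem}\label{embedding}
$P$ is a projective scheme. The map $j\colon P \to N$ given by $\tilde E$ is a regular embedding of codimension $e$ with normal bundle $\Omega_\varpi$. In particular $\omega_P \cong \omega_\varpi$.
\end{lem}
\begin{proof}
A $\tilde\sigma$-semistable object of class $v+u$ lies in $\cP$. So a non-zero map from $\O_x[-1]$ to it is injective in $\cP$, with cokernel in $\M$. The object is then one of the stable sheaves $\tilde E$, and $x$, $E$, and $q$ can be recovered from $\tilde E \subset \tilde E^{\vee\vee}$. Hence the locus in $S \times N$ where $\Hom(\O_x[-1],\tilde E) \ne 0$ injects into $N$. It remains closed when $N$ is replaced by the moduli space of semistable objects, so it is projective.

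Near $x$ we have $\tilde E \cong \mathcal I_x \oplus \O^{e}$. So near $(x,\tilde E)$ the universal sheaf on $S \times N$ is the cokernel of a map $f\colon \O \to \O^{e+2}$ that restricts on $S \times \{\tilde E\}$ to $(z_1,z_2,0,\dots,0)$, for local coordinates $z_1,z_2$. A family of pairs $(x,\tilde E)$ locally admits a fiberwise non-zero map $\O_x[-1] \to \tilde E$ exactly when $f$ pulls back to zero. Taking cones thus identifies the zero scheme of $f$ with $P$. The shape of $f$ shows that $P \to N$ is unramified, so it is a closed embedding.

By Lemma \ref{numerical}, $P$ is reduced of pure dimension $2n+2+e$, so the entries of $f$ form a regular sequence. The normal bundle of $P$ in $S \times N$ is therefore $\sHom(\Tor_1(\tilde E,\O_x),\Tor_0(\tilde E,\O_x))$. We have $\Tor_1 = \ell \otimes \omega_S$ and an exact sequence
\[ 0 \to \ell \otimes \Omega_S \to \Tor_0 \to \ker q \to 0. \]
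The first term accounts for the image of $T_S$ in the normal bundle. The quotient is $\sHom(\ell,\ker q) = \Omega_\varpi$.
\end{proof}

\begin{lem}\label{restriction}
Let $K$ be small, and let $\mathcal V$ be $\omega_\varpi$ or $\bigwedge^i T_\varpi$ with $i \ge 0$. The pushforwards of $K \otimes \mathcal V$ to $S \times M$ from $Q$ and from $P$ agree.
\end{lem}
\begin{proof}
Complete $S \times M$ at a point $(x,E)$ with $E$ polystable. In the local model, $\U$ becomes the constant equivariant bundle with fiber $E_x$. Then $Q$ becomes the base change of the locus $\mu=0$ in
\[ \big(X \times (E_x^\vee \setminus 0)\big)/\mathsf G. \]
The complement of $P$ is where $q \in E_x^\vee$ kills a non-zero subrepresentation. This is the unstable locus for framed quiver representations. Its Kempf--Ness strata are indexed by the dimension vector of the largest such subrepresentation, and $\nu$ acts with weight 1 on that subrepresentation and weight 0 on a complement. Since $q \ne 0$, the cocharacter $\nu$ is not central.

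If the weight-1 part of $E_x$ has dimension $r'$, then $\eta_\nu = x_\nu - \gamma_\nu + r'$. The bundle $T_\varpi = E_x^\vee/\CC q$ has weights $\le 0$, and $\omega_\varpi$ has weight $r'$. Now apply \eqref{resolution}.
\end{proof}

By flatness over $S$, the lemma remains true over a curve or a point of $S$. Over a point $x$, it gives isomorphisms
\[ H^q(\M,K) \cong H^q(P_x,K), \qquad \xi^e\colon H^{2n-q}(\M,K^\vee) \cong H^{2n+e-q}(P_x,K^\vee \otimes \omega_\varpi). \]
The fiber $P_x$ is projective of dimension $2n+e$, with dualizing sheaf $\omega_\varpi$. So Serre duality on $P_x$ proves that \eqref{duality} is perfect, the last map there being $\beta \mapsto \int_{P_x} \xi^e \beta$.

Next we need a self-intersection formula for the singular subvariety $P$. Let $\N$ be its normal bundle. Wedge product gives a map $\Omega_P \otimes \det\N^\vee \to \Omega_N^{e+1}|_P$, hence by duality a Gysin map $j_*\Omega_P \to \Omega_N^{e+1}[e]$. Also, $\Omega_\varpi$ has rank $e$, so there is a natural quotient map $\Omega^{e+1}_{P/\Mbar} \to s^*\Omega_S \otimes \omega_\varpi$. Together these give
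\begin{equation}\label{gysin}
j_*s^*\Omega_S \to \Omega_N^{e+1}[e] \to j_*(s^*\Omega_S \otimes \omega_\varpi)[e].
\end{equation}

\begin{lem}\label{self}
The composition \eqref{gysin} is $j_*$ of multiplication by $\pm r\xi^e$.
\end{lem}
\begin{proof}
It lies in a group $\Ext^e_N$, which is computed by a spectral sequence with terms
\[ \textstyle E_2^{p,i} = H^p(P, \bigwedge^i\Omega_\varpi \otimes s^*\sEnd(\Omega_S) \otimes \omega_\varpi). \]
By Serre duality and Lemma \ref{restriction}, this term is dual to
\[ \textstyle H^{2n+2+e-p}\big(S \times \M,\ \sEnd(\Omega_S) \otimes \varpi_*\bigwedge^iT_\varpi\big). \]
Here $\varpi_*\bigwedge^iT_\varpi$ is a vector bundle, and $S \times \M$ has a good moduli space of dimension $2n+2$. So $E_2^{p,i}=0$ for $p<e$. Using Lemma \ref{restriction} again,
\[ \Ext^e_N = E_2^{e,0} = H^0(S \times \M,\sEnd(\Omega_S)) \cdot \xi^e. \]
Since $\Omega_S$ is simple and $M$ is reduced and proper, \eqref{gysin} is multiplication by $c\,\xi^e$ for a locally constant function $c$ on $M$.

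To find $c$, let $C \subset S$ be a smooth very ample curve and let $P_C = P \cap s^{-1}(C)$. Take a stable $E \in \M$, and let $D \subset P_C$ be the bundle of one-dimensional quotients of $E|_C$. It is projective of dimension $e+1$, and $P$ is smooth along it. There the first map of \eqref{gysin} sends $s^*[C]$ to the cycle class of $P_C$. Integrating over $D$, the usual self-intersection formula gives
\[ c \cdot C^2 = \pm\int_D c_1(\O(C))\,c_e(\Omega_\varpi) = \pm r \cdot C^2. \qedhere \]
\end{proof}

\begin{lem}\label{span}
For $y,z \in S$, the space $\Ext^*(F\O_y,F\O_z)$ is spanned by the classes $h^iF(f)$ with $i \ge 0$ and $f \in \Ext^*(\O_y,\O_z)$.
\end{lem}
\begin{proof}
Choose the curve $C$ to miss $y$ and $z$, and let $Q_C = s^{-1}(C)$. Let $\E$ and $G$ be as in \S\ref{diagonal}. Tensor $\U$ and $\E$ with roots of line bundles from $\M$ and $N$ so that $\det F\O_z$ and $\det G\O_z$ become trivial. This does not affect the statement, and $\U$ now descends to a twisted bundle on $S \times \Mbar$. Let $\Gamma$ be the graph of $s$. On $S \times P_C$ we have an exact sequence
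\begin{equation}\label{modification}
0 \to \E \to \U \to \O_\Gamma(1) \to 0,
\end{equation}
up to a torsion line bundle, which does not affect Atiyah classes. The objects $T = \sHom(F\O_y,F\O_z)$ and $\tilde T = \sHom(G\O_y,G\O_z)$ agree on a neighborhood of $P_C$ in $P$, and there $G(f)$ agrees with $F(f)$.

Let $\phi \in H^q(\M,T)$. The class $[C]$ lifts to $H^1_C(S,\Omega_S)$, so by excision $s^*[C] \cdot \phi$ defines a class in $H^{q+1}(P,s^*\Omega_S \otimes j^*\tilde T)$. Tensoring the first map of \eqref{gysin} with $\tilde T$, we obtain
\[ \psi \in H_P^{q+r}(N,\tilde T \otimes \Omega_N^r). \]
As $r<m$, Proposition \ref{key} writes the image of $\psi$ in $H^*(N,\tilde T \otimes \Omega^r_N)$ as a sum of classes $\alpha \cdot \at(G\O_z)^l \circ G(f)$.

Restrict this equation to $P_C$ and pass to forms relative to $\Mbar$. The left-hand side becomes $\pm r\,\xi^e\, c_1(\O_C(C))\,\phi$ by Lemma \ref{self}. On the right, $G\O_z$ is pulled back from $\Mbar$, so its relative Atiyah class vanishes and only the terms with $l=0$ survive. The K\"unneth components of the relative Chern character of $\U$ lie in $\CC \oplus \CC h$, because only $\at_S$ contributes. So by \eqref{modification} and Riemann--Roch for $\Gamma$, each $\alpha$ becomes a polynomial in $h$, $\xi$, and the point class of $C$.

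Since $T$ is small, Lemma \ref{restriction} shows that the resulting equation in $H^*(P_C,T \otimes \omega_C \otimes \omega_\varpi)$ also holds on $Q_C$. Integrate it along the smooth proper map $Q_C \to \Mbar$, of relative dimension $r$. Monomials of degree $r$ in $\xi$ and the point class integrate to numbers that depend only on $v$ and $C$. We find that $\pm r\,C^2 \cdot \phi$ is a linear combination of classes $h^iF(f)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{generic}]
The trace $\Ext^*(F\O_y,F\O_y) \to H^*(\M,\O)$ is surjective because $r>0$. So by Lemma \ref{span} and \eqref{trace}, the powers of $h$ span $H^*(\M,\O)$. By \eqref{duality} the top non-zero degree is $2n$, which gives the first claim.

To show that $\kappa$ is an isomorphism it is enough to show that
\begin{equation}\label{fibers}
\textstyle\bigoplus_{i<n} \Ext^*(\O_y,\O_z)\,h^i \to \Ext^*(F\O_y,F\O_z)
\end{equation}
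is bijective for all $y$ and $z$. For $y \ne z$ both sides vanish by Lemma \ref{span}, so let $y=z$.

For injectivity we use a trace argument like that of \cite{mm}. Consider the pairing that sends $(fh^i, f'h^{i'})$ to the coefficient of $h^n$ in $h^{i+i'}\tr F(ff')$. By \eqref{trace}, it is zero for $i+i'<n-1$, and it is the Serre pairing of $f$ and $f'$ for $i+i'=n-1$. So it is non-degenerate, and \eqref{fibers} is injective.

In degrees $<2n$, the map \eqref{fibers} is surjective by Lemma \ref{span}. By \eqref{duality}, the target is then one-dimensional in degree $2n$ and zero above. So \eqref{fibers} is bijective.

Finally we return to the original surface. Undoing Lemma \ref{bundles} precomposes $F$ with an equivalence. So everything above holds there, using the generator $h'$ of $H^2(\M,\O)$ defined by the new surface. The group $\Ext^{2n}(F\O_y,F\O_y)$ is spanned by $h'^{\,n-1}F(f)$ with $\deg f=2$, and the trace is non-zero on it by \eqref{duality}. So by \eqref{trace}, the original $h$ is a non-zero multiple of $h'$.
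\end{proof}

\section{Walls}\label{walls}

Now let $\sigma$ be arbitrary, and let $\M_+ \subset \M$ be the open substack given by a nearby generic stability condition.

\begin{proof}[Proof of Theorem \ref{A}]
Suppose that $\M$ contains a stable object. The objects $\O_\M$ and $\sHom(Fa,Fb)$ are small, and small objects restrict to small objects on $\M_+$. So Lemma \ref{wallcross} extends all of Proposition \ref{generic} from $\M_+$ to $\M$. In particular $\kappa$ is an isomorphism. By Lemma \ref{small}, $F$ takes values in $\TT$, and for $K \in \TT$ we may apply \eqref{duality} to $K \otimes (Fa)^\vee$. This gives natural isomorphisms
\[ \Hom(K,Fa) = \Hom(Fa,K[2n])^* = \Hom(a,RK[2n])^* = \Hom(RK[2n-2],a). \]
So Lemma \ref{twist} applies with $\mathcal T = \TT$.

Conversely, suppose that $\M$ contains no stable object. We first construct a map $Y \to \M$ such that $h^n \ne 0$ on $Y$, and such that the pullback of $\U$ has a direct summand $A \boxtimes \O_Y$ with $A \ne 0$. Write $\M_+(x)$ for the stack of objects of class $x$ that are semistable for a nearby generic stability condition. By Lemma \ref{numerical}(b) there are two cases.

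\begin{enumerate}
\item There is an effective $a$ with $a^2=-2$ and $\langle a,v\rangle = -k<0$. The reflection $v-ka$ of $v$ is effective, of square $2n-2$. Choose $A \in \cP$ of class $ka$, and map $Y = \M_+(v-ka)$ to $\M$ by $E \mapsto E \oplus A$. Then $h^n \ne 0$ on $Y$ by Proposition \ref{generic}.

\item There is an effective isotropic $u$ with $\langle u,v\rangle=1$. The class $a=v-nu$ has $a^2=-2$ and $\langle a,u\rangle=1$, so one of $\pm a$ is effective. The reflection $u+a$ of $u$ is effective, and
\[ v = nu+a = n(u+a)+(n-1)(-a). \]
Either way, $v = nu'+v(A)$ with $u'$ effective, primitive, and isotropic, and with $0 \ne A \in \cP$. Map $Y = \M_+(u')^n$ to $\M$ by taking the direct sum of the $n$ objects and $A$. On each factor the universal functor is an equivalence with a twisted K3 surface, so its class $h_j$ is non-zero by \eqref{trace} and Serre duality. Thus $h^n = n!\,h_1\dotsm h_n \ne 0$ on $Y$.
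\end{enumerate}

Now suppose that $RF \cong \bigoplus_{i<n}[-2i]$, and let $b = A^\vee$. The map
\[ \textstyle\bigoplus_{i<n} \Ext^*(b,b)\,h^i \to \Ext^*(Fb,Fb) \]
is injective, as we see by restricting to $\M_+$. So it is bijective by counting dimensions. Hence $h^n \cdot \id_{Fb} = \sum_{i<n} h^iF(f_i)$ for some $f_i$. Pull this back to $Y$ and project to the endomorphisms of the summand $\operatorname{RHom}(A,A) \otimes \O_Y$ of $Fb$. We get an equation in
\[ \operatorname{End}^*(\Ext^*(A,A)) \otimes H^*(Y,\O). \]
Its left-hand side has a non-zero component along $H^{2n}(Y,\O)$, and its right-hand side has none. This is a contradiction.
\end{proof}

\section{Compatibility with flops}\label{flops}

We use the following form of Halpern-Leistner's theorem \cite[\S4]{hl_k3}; see also the proof of \cite[Thm.~1.2(iii)]{pt}. Let $v$ be primitive, let $\sigma$ lie on a wall and admit a stable object, and let $\zeta$ be very general. Then restriction from the window \eqref{window} to the twisted derived category of the moduli space on either side of the wall is an equivalence. (The theorem concerns the reduced derived stack, which here equals $\M$ because $\mu^{-1}(0)$ has the expected codimension.)

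By Lemma \ref{small}, the universal functor on the wall takes values in this window. It restricts to the universal functors on the two sides. So the wall-crossing equivalence intertwines those functors, and it is $\CC[h]$-linear. It remains to reach $M'$ by crossing only walls of this kind.

\begin{proof}[Proof of Theorem \ref{C}]
Write central charges as $\langle x+i\ell,-\rangle$. By \cite[Thm.~1.1]{br_k3}, a path of central charges lifts to $\Stab^\dagger(S)$ provided that $x$ and $\ell$ span a positive plane that is orthogonal to no class of square $-2$.

After moving $\sigma$ in its chamber and acting by $\widetilde{\mathrm{GL}}{}^+_2(\mathbb R)$, we may assume that $\ell$ is very general in $v^\perp$, that $x \perp \ell$, and that $\langle x,v\rangle>0$. Move $x$ to $v$ along a straight line. The only integral classes orthogonal to $\ell$ are the multiples of $v$, so this path lifts and meets no wall. Thus we may assume $x=v$.

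The Mukai isomorphism $v^\perp \cong \operatorname{NS}(M)$, with the appropriate sign, identifies $\ell$ with an ample class \cite{bm_proj}. Let $\ell' \in v^\perp$ correspond to a very general ample class on $M'$. The segment $\ell_t$ from $\ell$ to $\ell'$ lies in the interior of the movable cone. By \cite[Thm.~12.3]{bm_mmp}, no $\ell_t$ is orthogonal to a class $a$ with $a^2=-2$ and $\langle a,v\rangle=0$, or to an isotropic class $u$ with $\langle u,v\rangle \in \{1,2\}$. So the path $v+i\ell_t$ lifts to a path $\sigma_t$, ending at a generic $\sigma'$.

A class that is effective for $\sigma_t$ pairs positively with $x=v$. So each $\sigma_t$ satisfies Lemma \ref{numerical}(b), and hence admits a stable object. Let $\Phi$ be the composition of the equivalences at the finitely many walls on the path. Then $\Phi \circ F \cong F'$, and $\Phi$ conjugates $P_F$ to $P_{F'}$.

Finally we identify the last moduli space, as in \cite[Thm.~1.2]{bm_mmp}. None of these walls is divisorial \cite[Thm.~5.7]{bm_mmp}. So the universal objects on the two sides of each wall agree outside codimension 2, and the Mukai isomorphisms are compatible. The birational map from the moduli space of $\sigma'$-stable objects to $M'$ therefore takes an ample class to an ample class, and is an isomorphism.
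\end{proof}

\end{document}
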